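# Optimal stopping with a simulator in fully polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider optimal stopping of an arbitrary process with horizon $T$ and rewards in $[0,1]$, given only a simulator. We compute the value to accuracy $\varepsilon$, and run an $\varepsilon$-optimal stopping rule, with $T\cdot\mathrm{poly}(1/\varepsilon)$ operations. No assumption is made on the state space or the dynamics. Earlier bounds in this generality were exponential in $T$ or in a power of $1/\varepsilon$. We deduce a fully polynomial approximation scheme for Bayesian optimal stopping, a polynomial algorithm for high-dimensional American options in continuous time, and neural network approximations of size polynomial in the horizon. The method extends multilevel fixed-point recursion to a Bellman equation with no discount.

## 1. Introduction

### 1.1 The problem

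Let $P$ be a sub-Markov kernel on a measurable space $E$. The chain $(\xi_t)_{t\ge0}$ moves according to $P$, and the missing mass goes to a cemetery state $\dagger$. All functions on $E$ are extended by $0$ at $\dagger$. Let $\zeta=\min\{t:\xi_t=\dagger\}$, and assume that we know $T\ge1$ with
$$\sup_x\mathbb E_x\zeta\le T.$$
For a measurable reward $g:E\to[0,1]$, put
$$V(x)=\sup_\tau \mathbb E_x\,g(\xi_\tau),$$
where $\tau$ ranges over possibly randomized stopping times.

This includes every non-Markovian problem with $T$ exercise dates: the state is the whole history, and the chain is killed after the last date. It also includes problems with discount factor $\gamma$, where $T=1/(1-\gamma)$.

At any state $x$ that it has already seen, an algorithm may evaluate $g(x)$ or draw a sample from $P(x,\cdot)$. Each such call, arithmetic operation, comparison or biased coin flip counts as one operation.

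### 1.2 Previous results

- Nested simulation [3] has cost exponential in $T$. So do its multilevel refinements. For example, Şen, Hu and Kuhn [10] obtain $O(\varepsilon^{-2}\log^{2T-2}(1/\varepsilon))$.
- The multilevel fixed-point (MLFP) scheme of Beck, Jentzen, Kleinberg and Kruse [2] is polynomial in $1/\varepsilon$ for a fixed discount factor. Jentzen, Kleinberg and Kruse [8] use it to construct neural networks. The exponents diverge as $\gamma\to1$.
- Chen and Goldberg [5] gave the first algorithm that is polynomial in $T$ for fixed $\varepsilon$. Its cost is $\exp(O(\varepsilon^{-2}))\,T^{O(1/\varepsilon)}$. Recursive gradient methods for related multistage problems [4, 11] improve the dependence on the horizon, but remain exponential in a power of $1/\varepsilon$.
- AmaniHamedani, Aouad, Işık, Kesselheim and Saberi [1] ask for polynomial-time approximations of the Bayes-optimal stopping policy. For an instance $\mathcal I$ they obtain a $(1-\varepsilon)$-approximation in time $\mathrm{poly}\big(|\mathcal I|^{\log^*|\mathcal I|+1/\varepsilon}(1/\varepsilon)^{1/\varepsilon^2}\big)$.
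- Gonon [7] approximates stopping values by networks of size $\kappa d^{q}\varepsilon^{-r}$ for fixed $T$. The constants $\kappa,q,r$ may depend on $T$.

These results leave open whether optimal stopping can be solved at a cost polynomial in $T$ and $1/\varepsilon$ simultaneously.

### 1.3 New results

**Theorem 1.** There is an absolute constant $C$ with the following property. For every problem as above, every $x\in E$ and every $\varepsilon\in(0,1)$, each of the following can be done with at most $CT\varepsilon^{-C}$ operations in the worst case.

**(a)** Compute $\hat v$ with $\mathbb E(\hat v-V(x))^2\le\varepsilon^2$.

**(b)** Observing a trajectory from $x$ online, stop at a time $\tau$ with $\mathbb E_x g(\xi_\tau)\ge V(x)-\varepsilon$.

The linear dependence on $T$ is optimal, since the only nonzero reward may lie at the end of a deterministic path. The constant $C$ from our proof is enormous, so the theorem settles the complexity question without giving a practical method.

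The first consequence concerns the model of [1, Section 2.1]. Arbitrarily correlated rewards $r_1,\dots,r_n$ take values in a given set of $m$ nonnegative numbers. For any history, one oracle returns the conditional probability of any given next value. A second oracle returns the conditional expectation of $\max_t r_t$. For mixtures of product distributions, both oracles can be implemented in polynomial time [1].

**Corollary 2 (Bayesian stopping).** In this model, a randomized online rule earns at least $1-\varepsilon$ times the optimal online expected reward, using $m\cdot\mathrm{poly}(n/\varepsilon)$ operations and oracle calls.

**Corollary 3 (American options).** Let $dS_t=\mu(S_t)\,dt+\Sigma(S_t)\,dw_t$ in $\mathbb R^d$, with $S_0=x_0$ and $w$ a Brownian motion. Let $\mu,\Sigma$ be $\kappa$-Lipschitz for the Euclidean and Frobenius norms. Let $\varphi\ge0$ and $D\ge1$ satisfy
$$|\varphi(t,x)-\varphi(s,y)|\le D(|t-s|^{1/2}+|x-y|),\qquad |x_0|,\ |\mu(0)|,\ |\Sigma(0)|,\ \varphi(0,0)\le D .$$
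Then $\sup_{\tau\le1}\mathbb E\varphi(\tau,S_\tau)$ can be computed with root mean square error $\varepsilon$ using $C_\kappa\,\mathrm{poly}(D/\varepsilon)$ Euler steps, payoff evaluations and other operations. The constant $C_\kappa$ depends only on $\kappa$.

**Corollary 4 (Networks).** Let $\xi_{t+1}=F_t(\xi_t,\omega_t)\in\mathbb R^d$ for $0\le t<T$, with $F_t$ measurable and the $\omega_t$ independent. Let the rewards be $g_t:\mathbb R^d\to[0,1]$. Suppose that every $g_t$ and every $F_t(\cdot,\omega)$ is a ReLU network with at most $s\ge d$ parameters. Then, for every probability measure $\mu$ on $\mathbb R^d$, the time-zero value function is within $\varepsilon$ in $L^2(\mu)$ of a ReLU network with $\mathrm{poly}(sT/\varepsilon)$ parameters.

All these polynomials are universal.

### 1.4 The idea

We start from the key idea of [2, 8]. Each Bellman iterate is estimated as a cheaper iterate plus a small correction, and the correction needs only a bounded number of expensive samples. The cost is then exponential only in the depth of the recursion. A fixed discount makes this depth logarithmic.

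Without a discount we need another way to obtain logarithmic depth. We allow decisions only when a random, state-dependent clock rings. The rate of the clock is governed by the drifts of earlier approximations. A bounded number of Bellman steps then merges two approximations:

- one that nearly dominates $g$, but has large drift;
- one that is less accurate, but has small drift.

The result nearly dominates $g$ and inherits only a small fraction of the large drift. A triangular array of merges, of logarithmic depth, produces a function that nearly dominates $g$ and has almost no drift before the optimal stopping time. Such a function is close to $V$.

Several ingredients are classical. Stopping at Poisson times appears in [6]. Using independent samples to choose an action and to value it is the low-biased estimator of [3]. Identity (2) below is a form of the performance-difference identity. We also use uniformization, thinning and proximal regularization.

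## 2. Three tools

Functions are bounded and measurable, inequalities hold pointwise on $E$, and $\|\cdot\|$ is the supremum norm. We call $LU=PU-U$ the *drift* of $U$.

We use the standard facts that $V=\max(g,PV)$ and that $\tau^*=\min\{t:V(\xi_t)=g(\xi_t)\}\le\zeta$ is optimal [9, Chapter I].

### Mass

Define the seminorm
$$[f]=\sup_x\mathbb E_x\sum_{t<\tau^*}|f(\xi_t)|.$$
It is used only in the analysis. Note that $[1]\le T$.

**Lemma 5.** If $g-s\le U\le V$ for a constant $s\ge0$, then
$$V-U\le[LU]+s\qquad\text{and}\qquad[LU]\le2[(LU)^+]+s .$$

*Proof.* By Dynkin's formula,
$$\mathbb E_x\sum_{t<\tau^*}LU(\xi_t)=\mathbb E_xU(\xi_{\tau^*})-U(x)\ge V(x)-s-U(x)\ge-s .$$
The first inequality gives the first claim. The second claim follows from $|LU|=2(LU)^+-LU$. ∎

### Clocks

A *rate* is a function $\nu>0$ that is bounded above and bounded away from zero. The *$\nu$-clock* runs as follows. At the current state $y$, including the initial state, it rings with probability $\nu(y)/(1+\nu(y))$. Otherwise the chain moves one step.

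Let $R_\nu\Psi(x)$ be the expected value of $\Psi$ at the first ring, starting from $x$ and counting $0$ if the chain dies first. The operator $R_\nu$ is linear and positive, and $R_\nu1\le1$.

By first-step analysis, $W=R_\nu\Psi$ is the fixed point of the contraction $W\mapsto(\nu\Psi+PW)/(1+\nu)$. Thus it is the unique bounded solution of
$$LW=\nu\,(W-\Psi).\tag{1}$$
In particular $A=R_\nu(A-LA/\nu)$ for every function $A$, and hence
$$R_\nu\Psi=A+R_\nu\Big(\Psi-A+\frac{LA}{\nu}\Big).\tag{2}$$

### Noisy comparison

An *estimator of $F$ with deviation $s$* is a randomized procedure $\hat F$ whose output at each $x$ has mean exactly $F(x)$ and variance at most $s^2$. Every call of any procedure uses fresh randomness.

To *compare* $F_1$ and $F_2$ at $x$, call both estimators. The one with the larger output is the *winner*, with ties broken in a fixed way.

**Lemma 6.** Suppose both estimators have deviation $\sigma/2$. Compare $F_1$ and $F_2$, and then call the winner's estimator again. The output has mean in $[\max(F_1,F_2)-\sigma,\ \max(F_1,F_2)]$ and standard deviation at most $3\sigma/2$.

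*Proof.* Let $J$ be the winner's true value. Then
$$0\le\max(F_1,F_2)-J\le|\hat F_1-F_1|+|\hat F_2-F_2|,$$
and the right side has $L^2$ norm at most $\sigma$. The final call adds conditionally centred noise of $L^2$ norm at most $\sigma/2$. ∎

## 3. The merge step

**Definition.** A *cell of scale $\delta$* consists of a function $U$, a rate $\rho_U\ge|LU|$, a number $\Lambda_U>0$, and three procedures.

1. An online randomized **stopping rule** whose expected reward from $x$ is exactly $U(x)$. In particular $U\le V$.
2. An **estimator** of $U$ with deviation $\delta$.
3. A **marked coin**. At $x$ it returns $(B,Z)\in\{0,1\}\times\mathbb R$, with $Z=0$ whenever $B=0$, and
$$\Lambda_U\,\mathbb EB=\rho_U(x),\qquad\Lambda_U\,\mathbb EZ=LU(x),\qquad\mathbb EZ^2\le2\,\mathbb EB.\tag{3}$$

We refer to a cell by its function.

The *trivial cell* has $U=g$, $\rho_U=1$ and $\Lambda_U=1$. Its rule stops at once and its estimator returns $g(x)$. Its coin returns $(1,\ g(\xi_1)-g(x))$ for a simulated successor $\xi_1$. It is a cell of every scale.

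Fix the absolute constants
$$\eta=2^{-18},\qquad I=2^{22}+1 .$$
They satisfy $3(1-\eta)^{I-1}\le3e^{-16}\le\eta$.

**Lemma 7 (Merge).** Let $X,Y$ be cells of scale at most $4\delta$, with $Y\le X+\delta$. Suppose that one of the following holds:

- **(A)** $b=2/\eta$;
- **(B)** $b=1$, $\ Y\ge X-\delta$, and $V\le X+3\delta$.

Put
$$\nu=\frac{16\rho_Y+b\rho_X}{\delta}.$$
The construction below gives a cell $U$ of scale $\delta$ such that:

1. $U\ge Y-\delta/8$;
2. $\|U-X\|\le\delta$ in case (A);
3. $LU\le6\eta\delta\nu$;
4. $\rho_U\le|LU|+2\eta^2\delta\nu$.

*Proof.* Put $\sigma=\eta^2\delta$. By averaging $64\eta^{-4}$ calls, we obtain estimators $\hat X,\hat Y$ with deviation $\sigma/2$.

**Step 1: implementing the clock.** Let $\lambda=(16\Lambda_Y+b\Lambda_X)/\delta$. Define the *clock coin* $(B',Z')$ as follows.

- With probability $16\Lambda_Y/(\delta\lambda)$, flip the coin of $Y$ and return $(B,0)$.
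- Otherwise, flip the coin of $X$ and return $(B,\ \delta Z/b)$.

By (3),
$$\lambda\,\mathbb EB'=\nu,\qquad\lambda\,\mathbb EZ'=LX,\qquad\mathbb EZ'^2\le2\delta^2\,\mathbb EB'.$$

Now proceed in rounds. In each round, move the chain one step with probability $1/(1+\lambda)$. Otherwise flip the clock coin at the current state, and ring if $B'=1$.

At state $y$, a round produces a ring with probability $\nu(y)/(1+\lambda)$. So a ring precedes the next move with probability $\nu(y)/(1+\nu(y))$, and we have implemented the $\nu$-clock exactly. The mark of the successful flip satisfies
$$\mathbb E[Z'\mid\text{ring at }y]=\frac{LX(y)}{\nu(y)},\qquad\mathbb E[Z'^2\mid\text{ring at }y]\le2\delta^2.\tag{4}$$

**Step 2: Bellman iterates.** Let $\alpha=1$ in case (A) and $\alpha=3$ in case (B). We construct functions $W_0=X,W_1,\dots,W_I$. Each $W_i$ will be the value of a stopping rule, have an estimator with deviation $\sigma/2$, and satisfy
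$$\|W_i-X\|\le\alpha\delta.\tag{5}$$
This holds for $i=0$. Suppose it holds for $i$.

*The rule for $W_{i+1}$.* Run the $\nu$-clock along the observed trajectory. When it rings, switch with probability $\eta$ to the rule of $X$. Otherwise compare $W_i$ and $Y$ at the current state, and switch to the winner's rule. In both cases the new rule starts at the current state.

By Lemma 6, the value of this rule is $W_{i+1}=R_\nu\Psi_i$, where
$$\Psi_i=(1-\eta)\max(W_i,Y)+\eta X-\theta_i\tag{6}$$
for a function $\theta_i$ with $0\le\theta_i\le\sigma$.

The comparison errors are thus part of the definition of $\Psi_i$, and they cause no bias in estimating it. Take $1-\eta$ times the output in Lemma 6 and add $\eta\hat X$. This is an estimator $\hat\Psi_i$ of $\Psi_i$ with deviation $2\sigma$.

From (5) and $Y\le X+\delta$ we get $\|\max(W_i,Y)-X\|\le\alpha\delta$. Therefore
$$\|\Psi_i-X\|\le(1-\eta)\alpha\delta+\sigma\le\alpha\delta-\eta\delta/2.\tag{7}$$

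*The estimator for $W_{i+1}$.* Run the clock on a simulated trajectory from $x$. If it rings, let $y$ be the state and $Z'$ the mark. Form
$$\hat X(x)+\mathbf 1_{\{\text{ring}\}}\big(\hat\Psi_i(y)-\hat X(y)+Z'\big).\tag{8}$$
By (4), and by (2) with $A=X$, this has mean $W_{i+1}(x)$. By (4) and (7), its $L^2$ distance from $X(x)$ is at most
$$\sigma/2+3\delta+2\sigma+\sigma/2+\sqrt2\,\delta\le5\delta .$$
The average of $128\eta^{-4}$ independent copies therefore has deviation $\sigma/2$. This is the multilevel step: the number of samples does not depend on $\delta$.

*Bounds on $W_{i+1}$.* Since $X\ge Y-\delta$, equation (6) gives $\Psi_i\ge Y-2\eta\delta$. Also $|LY|/\nu\le\delta/16$. So (2) with $A=Y$ yields
$$W_{i+1}\ge Y-\delta/8.\tag{9}$$

In case (A) we have $|LX|/\nu\le\eta\delta/2$. Then (7), and (2) with $A=X$, give $\|W_{i+1}-X\|\le\delta$.

In case (B), inequality (9) and the hypotheses give
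$$X-9\delta/8\le W_{i+1}\le V\le X+3\delta .$$

This proves (5) for $i+1$. Set $U=W_I$. Claims 1 and 2 follow from (9) and (5).

**Step 3: the drift.** By (1), $LU=\nu H$, where $H=W_I-\Psi_{I-1}$. By (5) and (7), $\|H\|\le6\delta$.

Let $d_i=\|W_i-W_{i-1}\|$. Then $d_1\le3\delta$, and (6) gives
$$d_{i+1}\le\|\Psi_i-\Psi_{i-1}\|\le(1-\eta)d_i+\sigma .$$
Hence $d_I\le3\delta(1-\eta)^{I-1}+\sigma/\eta\le2\eta\delta$. Using $\max(W_{I-1},Y)\ge W_{I-1}$ in (6), we obtain
$$H\le(W_I-W_{I-1})+\eta(W_{I-1}-X)+\sigma\le6\eta\delta .$$
This is claim 3.

**Step 4: the new coin.** The average of eight copies of $\hat W_I-\hat\Psi_{I-1}$ is an estimator $\hat H$ of $H$ with deviation $\sigma$. Put $\Lambda_U=8\delta\lambda$.

The coin of $U$ first flips the clock coin. If $B'=0$, it returns $(0,0)$ with no further work. If $B'=1$, it draws $\hat H$, sets $a=\min(|\hat H|,6\delta)$, and returns
$$(B,Z)=\begin{cases}(1,\ \hat H/a)&\text{with probability }a/(8\delta),\\(1,\ 0)&\text{with probability }\sigma/(8\delta),\\(0,\ 0)&\text{otherwise.}\end{cases}$$

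Define $\rho_U=\Lambda_U\mathbb EB=\nu\,(\sigma+\mathbb Ea)$. This is a rate. Since $|H|\le6\delta$, we have $\big|a-|H|\big|\le|\hat H-H|$, and therefore
$$|LU|\le\rho_U\le|LU|+2\sigma\nu .$$
This gives claim 4.

It remains to check the last two conditions in (3). First, $\Lambda_U\mathbb EZ=\nu\,\mathbb E\hat H=LU$. Second, with the convention $0/0=0$,
$$\frac{\hat H^2}{a}\le2a+\frac{(\hat H-H)^2}{3\delta}.$$
Indeed, either $|\hat H|=a$, or $a=6\delta$ and $|\hat H|\le a+|\hat H-H|$. Hence $\mathbb E[\hat H^2/a]\le2(\mathbb Ea+\sigma)$, which gives $\mathbb EZ^2\le2\,\mathbb EB$. ∎

For the cost analysis, we record that the middle outcome of the new coin guarantees
$$\mathbb P(B'=1)\le8\eta^{-2}\,\mathbb P(B=1).\tag{10}$$

## 4. The triangular array

Fix an integer $K\ge1$. For $0\le k\le n\le K$ we define a cell $U_{k,n}$, with rate $\rho_{k,n}$, of scale
$$\delta_{k,n}=T\,2^k4^{-n}.$$
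Each $U_{0,n}$ is the trivial cell. For $k\ge1$, the cell $U_{k,n}$ is the merge at scale $\delta=\delta_{k,n}$ of the following inputs.

| Position | $Y$ | $X$ | $b$ |
|---|---|---|---|
| $n>k$ | $U_{k-1,n}$, of scale $\delta/2$ | $U_{k,n-1}$, of scale $4\delta$ | $2/\eta$ |
| $n=k$ | $U_{k-1,k}$, of scale $\delta/2$ | $U_{k-1,k-1}$, of scale $2\delta$ | $1$ |

**Proposition 8.** All these merges satisfy the hypotheses of Lemma 7. Moreover:

- **(a)** $U_{k,n}\ge g-\delta_{k,n}/4$, and $U_{k,n}\ge U_{k-1,n}-\delta_{k,n}/8$ if $k\ge1$;
- **(b)** $\|U_{k,n}-U_{k,n-1}\|\le\delta_{k,n}$ if $n>k$;
- **(c)** $[\rho_{k,n}]\le512^{\,n-k}\,\delta_{k,n}$.

Consequently,
$$0\le V-U_{k,k}\le\tfrac54\delta_{k,k}=\tfrac54\,T\,2^{-k}.\tag{11}$$

*Proof.* By Lemma 5, (a) and (c) at $(k,k)$ imply (11). We prove (a)–(c) by induction on $k$ and, for fixed $k$, on $n$.

For $k=0$, (a) and (b) are trivial. Statement (c) holds because $[1]\le T\le128^nT$.

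Let $k\ge1$ and write $\delta=\delta_{k,n}$.

*The hypotheses of Lemma 7.* Suppose $n>k$. Then (b) at $(k-1,n)$ and (a) at $(k,n-1)$ give
$$Y\le U_{k-1,n-1}+\frac\delta2\le U_{k,n-1}+\frac{4\delta}8+\frac\delta2=X+\delta .$$
So case (A) applies.

Suppose $n=k$. Then (b) at $(k-1,k)$ gives $\|Y-X\|\le\delta/2$, and (11) at $k-1$ gives $V-X\le5\delta/2$. So case (B) applies.

*Statements (a) and (b).* Write $U=U_{k,n}$. Claim 1 of Lemma 7 gives $U\ge Y-\delta/8$, and by induction $Y\ge g-\delta/8$. This proves (a). Claim 2 proves (b).

*Statement (c).* By claims 3 and 4 and Lemma 5,
$$[\rho_U]\le2[(LU)^+]+\frac\delta4+2\eta^2\delta[\nu]\le\Big(13\eta[\nu]+\frac14\Big)\delta.\tag{12}$$
Put $N=512^{n-k}\ge1$. By induction,
$$\frac{16[\rho_Y]}{\delta}\le16\cdot512N\cdot\frac12=2^{12}N .$$
If $n>k$, then
$$\frac{b[\rho_X]}{\delta}\le2^{19}\cdot\frac N{512}\cdot4=2^{12}N .$$
If $n=k$, then $b[\rho_X]/\delta\le2$. In both cases $[\nu]\le2^{13}N$. So (12) gives
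$$[\rho_U]\le\Big(\frac{13}{32}N+\frac14\Big)\delta\le N\delta.\qquad∎$$

## 5. The cost

One run of a clock may flip a very large number of coins. This number does not compound through the recursion, because the expensive work in a coin can be charged to its success probability.

Call $j=k+n\le2K$ the *depth* of $U_{k,n}$. Both inputs of a merge have smaller depth than its output. Also
$$\Lambda_U=8(16\Lambda_Y+b\Lambda_X)\le2^{23}\max(\Lambda_X,\Lambda_Y).$$
So every $\Lambda_U$ is at most $2^{46K}$. Since $\delta\ge4^{-K}$, every $\lambda=\Lambda_U/(8\delta)$ is at most $2^{48K}$.

Let $c$ be an absolute constant that bounds the cost of each procedure of the trivial cell. Let it also bound the bookkeeping in one coin flip, namely choosing an input, rescaling the mark and testing $B'$. Put
$$Q=c\,(2K+1)(1+2^{48K})\,T .$$

**Lemma 9.** There is an absolute constant $\Gamma$ such that, for every cell of depth $j$ and every starting state:

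- the estimator and the stopping rule have expected cost at most $\Gamma^jQ$;
- the coin has expected cost at most $c(j+1)+\Gamma^jQ\,\mathbb P(B=1)$.

*Proof.* This holds for trivial cells. Consider a merge of depth $j$, assume the claim for its inputs, and put $M=\Gamma^{j-1}Q\ge Q$. All implied constants below are absolute and independent of $\Gamma$.

Write $p(y)=\mathbb P(B'=1)$ at state $y$. The clock coin is a mixture of the two input coins. Its expected cost, including the bookkeeping, is therefore at most
$$c(j+1)+Mp(y).$$

A clock run has at most $(1+\lambda)T$ rounds in expectation. Let $y_1,y_2,\dots$ be the states at which it flips the clock coin. Then $\mathbb E\sum_ip(y_i)$ is the expected number of successful flips. This is at most $1$, because the run ends at the first success. A run thus has expected cost $O(Q)+M=O(M)$.

The estimator $\hat W_{i+1}$ uses a bounded number of clock runs and of calls to $\hat W_i,\hat X,\hat Y$. The rule for $W_{i+1}$ uses one clock run, at most one comparison, and at most one earlier rule. Since $I$ is an absolute constant, all these procedures have expected cost $O(M)$, and so does $\hat H$.

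The coin of $U$ calls $\hat H$ only when $B'=1$. Its expected cost is at most $c(j+1)+O(M)\,p(y)$. By (10), this is at most $c(j+1)+O(M)\,\mathbb P(B=1)$.

Choose $\Gamma$ larger than the implied constants. ∎

Take $K=\lceil\log_2(T/\varepsilon)\rceil+1$, so that $\delta_{K,K}\le\varepsilon/2$. By (11), the value of the rule of $U_{K,K}$ is within $5\varepsilon/8$ of $V$. Its estimator has deviation $\varepsilon/2$. Together with Lemma 9, this proves the following.

**Proposition 10.** Both tasks in Theorem 1 can be done at expected cost $(2T/\varepsilon)^{O(1)}$.

## 6. Linear dependence on the horizon

We now screen out all but $O(\varepsilon^{-2})$ exercise dates, in expectation, and then apply Proposition 10.

Let $\ell$ be a power of two in $[8/\varepsilon,16/\varepsilon]$. Replace $g$ by $\lfloor\ell g\rfloor/\ell$. This lowers every reward, and hence $V$, by at most $1/\ell$. In this section $g$ and $V$ refer to the rounded problem.

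A *probe* from $x$ simulates the chain until the first $t\ge1$ such that $\xi_t=\dagger$ or $g(\xi_t)\ge g(x)$. It *fails* if it ends at $\dagger$. Let $q(x)$ be the probability of failure. Stopping where the probe ends shows that $PV\ge(1-q)g\ge g-q$. Hence
$$V-PV\le q.\tag{13}$$

To *screen* a state, run $\ell$ independent probes, and keep the state if at least one fails. The probability of keeping it is $\pi=1-(1-q)^\ell$. It satisfies
$$\ell q(1-\pi)\le\pi\le\ell q.\tag{14}$$
The lower bound holds because exactly one probe fails with probability $\ell q(1-q)^{\ell-1}$.

Let $P'$ be the kernel that follows the chain, screening each new state, until a state is kept or the chain dies. Let $V'$ be the value function of $(P',g)$.

Any rule for $P'$ can be run online on the original chain, by screening the observed states. In particular $V'\le V$.

**Lemma 11.** From every starting state:

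1. the $P'$-chain has expected lifetime at most $2\ell^2$;
2. one step of $P'$ has expected cost $O(\ell^2T)$;
3. $V'\ge V-1/\ell$.

*Proof.* (1) By the Markov property, $\mathbb E_x\sum_{t<\zeta}q(\xi_t)$ is the expected number of times $t<\zeta$ such that $g(\xi_s)<g(\xi_t)$ for all $t<s<\zeta$. Distinct such times have distinct rewards, so there are at most $\ell+1$ of them. By (14), the expected lifetime is at most $1+\ell(\ell+1)\le2\ell^2$.

(2) For $t<\zeta$, let $t^+$ be the first $s>t$ such that $s=\zeta$ or $g(\xi_s)\ge g(\xi_t)$. For times $t$ with the same reward, the intervals $[t,t^+)$ are disjoint. Hence
$$\sum_{t<\zeta}(t^+-t)\le(\ell+1)\zeta .$$
Given the path up to time $t$, a probe from $\xi_t$ has the same expected length as $t^+-t$. So screening an entire trajectory costs $O(\ell^2T)$ in expectation. This also bounds the cost of one step of $P'$.

(3) Put $\Delta=PV-P'V'$. Since $P'f=P(\pi f+(1-\pi)P'f)$, we have $\Delta=PG$, where
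$$G=V-\pi V'-(1-\pi)P'V'.$$
At states where $V=PV$, the bound $V'\ge P'V'$ gives $G\le\Delta$. At all other states $V=g\le V'$, so (13) and (14) give
$$G\le(1-\pi)(V-P'V')\le(1-\pi)(q+\Delta)\le\frac\pi\ell+(1-\pi)\Delta .$$
In both cases $G-1/\ell\le(\Delta-1/\ell)^+$. Since $P1\le1$, it follows that
$$(\Delta-1/\ell)^+\le P(\Delta-1/\ell)^+ .$$
Iterating and using $P^t1\le T/t$ gives $\Delta\le1/\ell$. Finally, $V-V'\le\Delta^+\le1/\ell$. ∎

**Proof of Theorem 1.** Apply Proposition 10 to $(P',g)$, with horizon bound $2\ell^2$ and accuracy $\varepsilon/4$. For the original problem, the total error is at most $2/\ell+\varepsilon/4\le\varepsilon/2$. By Lemma 11, the expected cost is at most $T(2/\varepsilon)^{O(1)}$.

To obtain a worst-case bound, abort when the cost reaches $4/\varepsilon^2$ times this bound. By Markov's inequality, this happens with probability at most $\varepsilon^2/4$. On aborting, output $0$ in task (a) and stop in task (b). Otherwise, in task (a), clip the estimate to $[0,1]$. The total error is then at most $\varepsilon$. ∎

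**Bit complexity.** The algorithm learns about a state only its rounded reward and whether it is $\dagger$. Its estimates are formed by sums, comparisons and multiplications by rational constants; note that $\hat H/a\in\{1,-1,\hat H/(6\delta)\}$.

These constants have $O(\log\ell)$ bits and denominators of the form $2^u3^v$, and the operations are nested to depth $O(\log\ell)$. So all estimates and coin probabilities have $O(\log^2\ell)$ bits.

Approximate each biased coin with $O(\log(2T/\varepsilon))$ fair bits, and adjust $\varepsilon$ by a constant factor. The algorithm then runs on a probabilistic Turing machine with access to the simulator, in time $\mathrm{poly}(T/\varepsilon)$.

## 7. Proofs of the corollaries

**Proof of Corollary 2.** We use the change of measure by the prophet's reward, which is also used for sampling in [1].

For a history $x$, let $h(x)=\mathbb E[\max_tr_t\mid x]$, and let $g(x)$ be its last reward. Put $g(\emptyset)=0$. Then $h$ is a martingale and $g\le h$. Histories with $h=0$ contribute no reward and can be ignored.

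On the other histories, define
$$P^h(x,y)=P(x,y)\,h(y)/h(x).$$
One step of $P^h$ costs $O(m)$ operations and oracle calls. For every randomized stopping rule,
$$\mathbb E\,g(\xi_\tau)=h(\emptyset)\,\mathbb E^h\big[(g/h)(\xi_\tau)\big].$$

Apply Theorem 1(b) to $(P^h,g/h)$, with $T=n+1$ and accuracy $\varepsilon/n$. Run the resulting rule on the true trajectory. The cost bound still holds, because it is a worst-case bound.

The rule loses at most $\varepsilon h(\emptyset)/n$. The optimal online reward is at least $\max_t\mathbb Er_t\ge h(\emptyset)/n$. ∎

**Proof of Corollary 3.** Let $\bar S$ be the Euler scheme with $N$ steps. The Itô isometry and the inequalities of Doob and Gronwall give the standard dimension-free bounds
$$\mathbb E\sup_{t\le1}|S_t|^2\le C_\kappa D^2,\qquad\mathbb E\max_j|S_{j/N}-\bar S_j|^2\le C_\kappa D^2/N .$$
If $\tau'$ is a stopping time $\tau$ rounded up to the grid, the Itô isometry also gives $\mathbb E|S_{\tau'}-S_\tau|^2\le C_\kappa D^2/N$.

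By the Markov property, the Euler stopping problem has the same value in the Brownian filtration as in its own. So the continuous and discrete values differ by at most $C_\kappa D^2N^{-1/2}$.

Moreover, $\mathbb E\max_j\varphi(j/N,\bar S_j)^2\le C_\kappa D^4$. Capping the payoff at a level $R$ therefore changes the value by at most $C_\kappa D^4/R$.

Choose $N$ of order $D^4\varepsilon^{-2}$ and $R\ge1$ of order $D^4/\varepsilon$, so that both errors are at most $\varepsilon/3$. Apply Theorem 1 to the reward $\min(\varphi,R)/R$ with accuracy $\varepsilon/(3R)$. ∎

**Proof of Corollary 4.** As in [8], we freeze the randomness of an estimator.

Take the Turing machine of Section 6 with accuracy $\varepsilon/2$. Draw in advance its random bits, and a noise value $\omega_{j,t}$ for each simulator call $j$ and date $t$. By Fubini's theorem, some realization gives a deterministic output $\hat v(x)$ with $\|\hat v-V\|_{L^2(\mu)}\le\varepsilon/2$.

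Unroll the machine into a Boolean circuit of polynomial size, with polynomially many slots for simulator calls. ReLU units compute Boolean gates exactly.

Put $z_0=x$. In slot $j$, the circuit supplies bits $\beta_{i,t}$ that select a stored state $z_i$ and its date $t$. The new state is
$$z_j=\sum_{i<j}\sum_t\beta_{i,t}\,F_t(z_i,\omega_{j,t}).$$
Its reward is selected in the same way. The circuit receives the rounded reward through $\ell$ threshold tests.

It remains to implement multiplication by a bit $\beta$ and a threshold test. For a parameter $R$, use
$$\beta u=(u+R(2\beta-1))^+-R\beta\qquad\text{if }|u|\le R,$$
$$\mathbf 1_{\{u\ge a\}}=(1+R(u-a))^+-(R(u-a))^+\qquad\text{if }u\notin(a-1/R,\ a).$$
Clip the output to $[0,1]$. The resulting network has size $\mathrm{poly}(sT/\varepsilon)$, independently of $R$.

For fixed $x$, the exact computation involves finitely many values $u$. So the network outputs $\hat v(x)$ for all sufficiently large $R$. By dominated convergence, some $R$ makes its $L^2(\mu)$ distance from $\hat v$ at most $\varepsilon/2$. ∎
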